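# On the pro-$\ell$ Hom-form of the birational anabelian conjecture for global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ne\ell$ be primes with $\ell\le 7$ or $p\equiv\pm1 \pmod\ell$. We prove that every open homomorphism between geometrically pro-$\ell$ Galois groups of global function fields of characteristic $p$ comes from a field embedding. No condition is imposed on decomposition or inertia groups. We also show that openness is automatic as soon as the pro-$\ell$ image is not metacyclic.

**Contents**

§0. Introduction
§1. Generalities on curves and local systems
§2. Basic properties of homomorphisms to pro-$\ell$ Galois groups
§3. Abelian varieties and canonical differentials
§4. The fibers of the local correspondence
§5. Recovering the field structure

## §0. Introduction

Let $K$ and $L$ be global function fields of characteristic $p$, and let $\mathbb F$ be an algebraic closure of $\mathbb F_p$. Write $G_K$ for the absolute Galois group of $K$, and set $\overline G_K=G_{K\mathbb F}$. For a set $\Sigma$ of primes, let $G_K^{(\Sigma)}$ be the quotient of $G_K$ in which $\overline G_K$ is replaced by its maximal pro-$\Sigma$ quotient. For a prime $\ell$, let $G_K^\ell=\operatorname{Gal}(K^\ell/K)$ be the maximal pro-$\ell$ quotient of $G_K$. We are concerned with the following statement.

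**Hom-form.** *The natural map*
$$\operatorname{Hom}(L,K)^{\rm sep}\to \operatorname{Hom}^{\rm open}(G_K^{(\Sigma)},G_L^{(\Sigma)})/\operatorname{Inn}(G_L^{(\Sigma)})$$
*is a bijection, where the left side is the set of separable embeddings.*

When $\Sigma$ contains all primes, this is Grothendieck's birational anabelian conjecture for global function fields.

For isomorphisms, the statement is due to Uchida when $\Sigma$ contains all primes ([Uchida1]). Saïdi and Tamagawa extended it to the set of primes $\ne p$ ([ST1]) and to certain other large sets ([ST3]). Pop treated isomorphisms in higher dimension (cf. [Pop]). In characteristic $0$, the relative Hom-form over sub-$p$-adic fields is known, even in a pro-$p$ version ([Mochizuki], [CP]). For solvably closed extensions of number fields, the Hom-form was conjectured in [Uchida2] and recently proved in [OpenAI], after work of Hoshi ([Hoshi]). The closest earlier result for global function fields is the following.

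**Theorem (Saïdi–Tamagawa [ST2]).** *Let $\Sigma$ be the set of all primes, or of all primes $\ne p$. An open homomorphism comes from a field embedding if and only if it is proper and inertia-rigid.*

Here "proper" means that each decomposition group is mapped openly into a decomposition group, and that the resulting map on places has finite fibers. "Inertia-rigid" means that the maps on tame inertia groups are positive integral multiples of a single isomorphism.

Local theory supplies neither condition. It gives only a map from some set of places of $K$ to the places of $L$. A priori this set may have density zero and the fibers may be infinite. In the pro-$\ell$ case there is a further difficulty, since Kummer theory sees only the $\ell$-primary parts of the values of functions.

We remove both conditions, and we do so already at the pro-$\ell$ level. Call a prime $\ell\ne p$ **suitable** if
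$$\ell\le7\qquad\text{or}\qquad p\equiv\pm1\pmod \ell .$$
To a suitable $\ell$ we attach in §1 a finite field $k_0$, which depends only on $p$ and $\ell$. All homomorphisms of profinite groups are continuous. Our first main result is the following.

**Theorem A.** *Let $\tilde K/K$ and $\tilde L/L$ be Galois extensions. Assume that, for some suitable $\ell$, the field $\tilde L$ contains $k_0$ and has no cyclic extension of degree $\ell$. Then, for every open homomorphism $\sigma:\operatorname{Gal}(\tilde K/K)\to\operatorname{Gal}(\tilde L/L)$, there is a unique embedding $\iota:\tilde L\to\tilde K$ such that $\iota\circ\sigma(g)=g\circ\iota$ for all $g$ and $K/\iota(L)$ is separable.*

*In particular, the Hom-form holds for every set $\Sigma$ containing a suitable prime.*

Thus $\Sigma=\{2\}$ suffices if $p\neq2$, and $\Sigma=\{3\}$ suffices if $p\ne3$. The profinite, prime-to-$p$ and prosolvable cases are covered for every $p$. Our second main result does not assume openness.

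**Theorem B.** *Let $\ell$ be suitable and $L\supset k_0$. Let $\sigma:G_K\to G_L^\ell$ be any homomorphism. Then either the image of $\sigma$ is metacyclic (an extension of one procyclic group by another), or $\sigma$ is induced by a unique embedding $\iota:L^\ell\to K^{\rm sep}$ with $K/\iota(L)$ separable.*

The first alternative does occur, for instance for maps into a decomposition group. To dispense with openness we use the following result, valid for every $\ell\ne p$ (cf. Proposition 1.1).

**Theorem C.** *Let $C$ be a proper smooth curve of genus $\ge2$ over a finite field. A finitely generated closed subgroup of $\pi_1(C_{\mathbb F})^\ell$ which is normalized by a lift of a nonzero power of Frobenius is trivial or open.*

Weight arguments for cyclic subgroups go back to [Nakamura]. For homomorphisms assumed to respect decomposition groups, a related dichotomy appears in [CV].

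The proof of Theorem B runs as follows. Take $L=k(u)$, and let $D(y)$ be the set of points of the curve of $K$ which local theory sends to $y\in\mathbb P^1$. We pull back rank two local systems along $\sigma$. Semicontinuity of Newton polygons shows that $D(y)$ is finite. By a theorem of Drinfeld, certain of these pull-backs come from abelian varieties. A $p$-adic limit of divisibilities between $L$-functions shows that their $p$-divisible groups behave like those of elliptic curves. This produces differentials with known residues, whose divisors are known up to a bounded error. Additive combinatorics then shows that the $D(y)$ are the fibers of a rational function, which we take as $\iota(u)$.

In §1 we prove Theorem C and construct two local systems. In §2 we prove finiteness of the fibers. The differentials are constructed in §3, and the rational function in §4. In §5 we prove Theorems B and A.

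Suitability is used only to construct the local system of Proposition 1.3. We do not know whether Theorems A and B hold for the remaining primes $\ell\ne p$.

## §1. Generalities on curves and local systems

### 1.1. Notations

We regard all constant fields as subfields of $\mathbb F$. For a finite field $k\supset\mu_{\ell^2}$, let $k_\infty$ be its $\mathbb Z_\ell$-extension. Then $k_\infty^\times$ is $\ell$-divisible, and $\operatorname{Gal}(\mathbb F/k_\infty)$ has order prime to $\ell$. The letter $Q$ runs over the orders of the finite fields between $k$ and $k_\infty$.

The *rank* of a pro-$\ell$ group is its minimal number of generators. A *sheaf* is a lisse $\overline{\mathbb Q}_\ell$-sheaf. It is *pro-$\ell$* if its monodromy group is. We fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$.

For a proper, smooth, geometrically connected curve $C$ over $k_\infty$, set $\Pi_C=\pi_1(C)^\ell$. The $\ell$-adic cohomology of $C$, and of each of its étale $\ell$-covers, is a direct summand of the geometric cohomology and satisfies Poincaré duality. Hence $\Pi_C$ is trivial or an oriented pro-$\ell$ surface group, and the Hurwitz formula holds for the ranks of these groups. Frobenius acts on $H_1(\Pi_C,\mathbb Z_\ell)$ with weight $1$, and on $H_2(\Pi_C,\mathbb Z_\ell)$ with weight $2$.

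### 1.2. Frobenius-stable subgroups

If the $\ell$-torsion of the Jacobian is rational over $k$, then $\Pi_C=\pi_1(C_{\mathbb F})^\ell$. So the following implies Theorem C.

**Proposition 1.1.** *Assume that $\Pi=\Pi_C$ is non-abelian. Let $H\subset\Pi$ be a finitely generated closed subgroup, stable under a lift $F$ of a nonzero power of Frobenius. Then $H$ is trivial or open.*

*Proof.* Suppose that $H\ne1$ has infinite index. Then $H$ is free pro-$\ell$. We replace $F$ by a power whenever necessary, and omit the coefficients $\mathbb Z_\ell$.

If $H'\subset H$ is open, then $H_1(H')=\varprojlim H_1(U)$, where $U$ runs over the open subgroups of $\Pi$ containing $H'$. So $H_1(H')$ has weight $1$. After replacing $\Pi$ by an open subgroup containing $H$, we may assume that $H_1(H)$ is a direct summand of $H_1(\Pi)$ of corank $c\ge2$. The relative homology is then as follows: $H_0(\Pi,H)=0$, the group $H_1(\Pi,H)$ is free of rank $c$ and weight $1$, and $H_2(\Pi,H)=\mathbb Z_\ell\cdot[\Pi]$.

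Set $P=H_1(\Pi)/H_1(H)^\perp$, where $\perp$ refers to the intersection form, and set $\Lambda=\mathbb Z_\ell[[P]]$. Note that $P\neq0$. The groups $H_*(\Pi,H;\Lambda)$ are computed by a minimal complex $\partial:\Lambda\to\Lambda^c$ in degrees $2$ and $1$.

We claim that $\partial=0$. Otherwise its leading term for the augmentation filtration is a nonzero $F$-equivariant map
$$H_2(\Pi,H)\to H_1(\Pi,H)\otimes\operatorname{Sym}^sP .$$
Weights force $s=1$. For $s=1$ the map is dual to the cup product of $H^1(\Pi,H)$ with $\operatorname{Hom}(P,\mathbb Z_\ell)$. This product vanishes by the definition of $P$, which proves the claim. Thus $[\Pi]$ lifts to a class $z\in H_2(\Pi,H;\Lambda)$.

Let $a\in H^1(\Pi,H)$, and consider $z\cap a\in H_1(\Pi;\Lambda)$. Let $\chi\ne1$ be a character of $P$ of finite order. As $H_2(\Pi;\chi)=0$, the group $H_2(\Pi,H;\chi)$ embeds in $H_1(H;\chi)$, so it has weight $1$. Since $a$ has weight $-1$ and $H_1(\Pi;\chi)$ has weight $1$, the specialization of $z\cap a$ at $\chi$ is zero.

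Now compute $H_*(\Pi;\Lambda)$ by a minimal complex $\Lambda\to\Lambda^{2g}\to\Lambda$, and let $\rho\ne0$ be the image of $1$ in $\Lambda^{2g}$. The characters $\chi$ are Zariski dense, so a cycle representing $z\cap a$ is proportional to $\rho$. As $\Lambda$ is factorial, all such cycles lie in one free submodule of rank one. Specializing at the trivial character, we find that the classes $[\Pi]\cap a$ span a module of rank $\le1$. By Poincaré duality this rank is $c\ge2$, a contradiction. ∎

### 1.3. Two local systems on the projective line

Fix a $p$-adic valuation $v$ of $\overline{\mathbb Q}$. Consider a rank two sheaf on a curve over a finite field, with algebraic Frobenius eigenvalues $\alpha_x,\alpha'_x$. Its *gap* at $x$ is $|v(\alpha_x/\alpha'_x)|/v(\sharp k(x))$. This also makes sense at a boundary point with finite local monodromy. We use two known facts.

* The gap takes its maximal value, called the *generic gap*, at all but finitely many points ([DK], Theorem 1.3.3, which rests on [Abe]).
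* An irreducible sheaf with algebraic determinant has algebraic Frobenius eigenvalues ([Lafforgue]).

We also use the rank two hypergeometric sheaves on $\mathbb P^1\smallsetminus\{0,1,\infty\}$ whose stalk at $\lambda$ is
$$H^1_c\big(\mathbb A^1\smallsetminus\{0,1,\lambda\},\ \chi(t^a(t-1)^b(t-\lambda)^c)\big),$$
where $\chi$ is a Kummer character of $\ell$-power order and $\chi^a,\chi^b,\chi^c,\chi^{a+b+c}$ are nontrivial (cf. [Katz2]). They are tame, geometrically irreducible and pure of weight $1$. When $\lambda$ meets another branch point, the local monodromy is, up to a scalar, a pseudo-reflection whose determinant is the product of the two local characters. The scalar is $\chi^c$ at $\infty$ and is trivial at $0$ and $1$. These sheaves are pro-$\ell$, because $\chi$ is trivial modulo the prime above $\ell$.

**Proposition 1.2.** *There is a pro-$\ell$ sheaf $V'$ of rank two on $\mathbb P^1\smallsetminus\{0,1,\infty\}$ with algebraic Frobenius eigenvalues and finite local monodromy, whose geometric monodromy has Zariski closure containing $SL_2$. For a suitable valuation $v$, its gap at some point $y_0\in\mathbb P^1(\mathbb F)$ is not the generic gap.*

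*Proof.* Take $a=b=c=1$ and $\chi$ of order $\ell^4$. The three projective local monodromies have finite order $>5$. With irreducibility, this excludes all proper algebraic subgroups of $PGL_2$.

Suppose that the generic gap is zero for every $v$. Then the values of $\operatorname{Tr}^2/\det$ at Frobenius elements are integers of a fixed cyclotomic field, with all conjugates bounded by $4$. They form a finite set, which contradicts Chebotarev's theorem.

So choose $v$ with positive generic gap. Pass to a proper cover of $\mathbb P^1$ on which $V'$ is unramified. The crystalline companion of $V'$ there is irreducible ([Abe]). If the gap were constant, this companion would have a nontrivial slope filtration ([Katz1]), which is impossible. ∎

**Proposition 1.3** (An Extremal Local System). *Let $\ell$ be suitable. There exist a finite set $S_0\supset\{0,1,\infty\}$, a geometrically irreducible pro-$\ell$ sheaf $V$ of rank two on $\mathbb P^1\smallsetminus S_0$, and an embedding $j:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, with the following properties.*

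(i) *$V$ is pure of weight $1$, $\det V=\overline{\mathbb Q}_\ell(-1)$, and the monodromy at each point of $S_0$ is unipotent and nontrivial.*

(ii) *$j$ maps all Frobenius traces of $V$ into $\mathbb Z_p$.*

(iii) *The set $Z_0$ of geometric points at which the trace is not a $j$-adic unit has $(p-1)(\sharp S_0-2)/2$ elements.*

*Proof.* For $\ell=2,5,7$, take $H^1$ of the universal elliptic curve over $X(4)$, $X_1(5)$, $X_1(7)$, respectively. These curves have genus $0$ and the families are semistable. Assertion (iii) is Igusa's count of supersingular points (cf. [KM], Chapter 12).

Now let $\ell$ be odd and $p\equiv\pm1\pmod\ell$. This includes $\ell=3$. Take the hypergeometric sheaf of $\chi(\Phi)$, where $\Phi(t)=t(t-\lambda)/(t-1)$ and $\chi$ has order $\ell$. Let $V$ be its pull-back by $\lambda=s^\ell$. It extends across $s=0$. Its monodromy at $\mu_\ell\cup\{\infty\}$ is unipotent, and is nontrivial by irreducibility.

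The involution $t\mapsto\lambda(t-1)/(t-\lambda)$ sends $\Phi$ to $\lambda^2/\Phi$, so the traces of $V$ for $s\neq0$ are real. Hence $V\simeq V^\vee(-1)$. The pairing is alternating, as the geometric monodromy is dense in $SL_2$. This gives (i). The eigenvalues at $s=0$ are then the Jacobi sum $J=-\sum_t\chi(t^2/(t-1))$ and its complex conjugate. So all traces lie in $\mathbb Z[\zeta_\ell+\zeta_\ell^{-1}]$, where $p$ splits completely. This gives (ii).

For (iii), choose $j$ so that $\chi(t)$ reduces to $t^M$ on $\mathbb F_q$, where $M=(q-1)(\ell-1)/2\ell$. Let $M=\sum e_ip^i$ be the expansion in base $p$. By Lucas's congruence, the character sum at $\lambda\in\mathbb F_q$ reduces to
$$\pm\sum_r\binom Mr\binom{q-1-M}r\lambda^{M-r}=\pm\prod_i h_{e_i}(\lambda)^{p^i},\qquad h_e=\sum_r\binom er\binom{p-1-e}r\lambda^{e-r}.$$
Let $e<(p-1)/2$. Then $h_e$ has degree $e$, and $h_e(0)h_e(1)\ne0$. Its roots are simple, since it has degree $<p$ and satisfies a hypergeometric differential equation. Moreover, $h_{p-1-e}=\lambda^{p-1-2e}h_e$.

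If $p\equiv1$, all digits equal $e=(p-1)(\ell-1)/2\ell$, and $J$ is a unit. So $\sharp Z_0=\ell e$.

If $p\equiv-1$, the digits alternate between $e=(p+1)(\ell-1)/2\ell-1$ and $p-1-e$. Here $J$ and its conjugate have the same positive valuation. So $\sharp Z_0=\ell e+1$.

In both cases $\sharp Z_0=(p-1)(\ell-1)/2$, as required. Finally, change the coordinate so that $S_0\supset\{0,1,\infty\}$. ∎

From now on $\ell$ is suitable. Let $k_0\supset\mu_{\ell^2}$ be a finite field over which $V$ and $V'$ are defined and pro-$\ell$, and over which $y_0$ and all points of $S_0\cup Z_0$ are rational. Define $w:\mathbb P^1(\mathbb F)\to\mathbb Z$ by
$$w=-(p-1)\ \text{on }S_0,\qquad w=2\ \text{on }Z_0,\qquad w=0\ \text{elsewhere}.$$
Since $0,\infty\in S_0$, Proposition 1.3(iii) says that
$$\sum_{c\in k_0^\times}w(c)=0.\tag{1.1}$$

## §2. Basic properties of homomorphisms to pro-$\ell$ Galois groups

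Let $L$ be the function field of a proper smooth curve $Y$ with constant field $k\supset k_0$. Let $K\supset k$ be the function field of a proper smooth curve $X$ of genus $g_X$, and let $\overline X$ be the curve of $K\mathbb F$. We fix a homomorphism
$$\sigma:G_K\to G_L^\ell\quad\text{whose image is not metacyclic.}$$

The group $\Delta=\operatorname{Gal}(L^\ell/Lk_\infty)$ is free pro-$\ell$. Hence our assumption means that $H=\sigma(G_K)\cap\Delta$ is free of rank $\ge2$. It is therefore preserved under finite extensions of $K$.

By class field theory, every homomorphism $G_K\to\mathbb Z_\ell$ kills $\overline G_K$. It follows that $\sigma(G_K)\ne H$, and then that $H=\sigma(\overline G_K)$.

We recall the local theory of [ST2], Propositions 1.5 and 2.2. Call a place $\tilde x$ of $K^{\rm sep}$ *active* if $\sigma(I_{\tilde x})\ne1$. For an active place there is a unique place $\phi(\tilde x)$ of $L^\ell$ such that
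$$\sigma(D_{\tilde x})\subset D_{\phi(\tilde x)},\qquad \sigma(I_{\tilde x})\subset I_{\phi(\tilde x)}\simeq\mathbb Z_\ell(1).$$
The map $\phi$ is equivariant with respect to $\sigma$. Decomposition groups of distinct places of $L^\ell$ intersect trivially.

**Definition 2.1.** For $y\in Y(k_\infty)$, let $D(y)\subset\overline X(\mathbb F)$ be the set of points below active places $\tilde x$ such that $\phi(\tilde x)$ lies above $y$. These sets are pairwise disjoint. Write $D(S)=\bigcup_{y\in S}D(y)$.

**Lemma 2.2.** (i) *Let $\Delta_C\subset\Delta$ be an open subgroup, with corresponding curve $C$ over $k_\infty$. Then the image $H_C$ of $H\cap\Delta_C$ in $\Pi_C$ is open.*

(ii) *$D(y)\ne\emptyset$ for all but finitely many $y\in Y(k_\infty)$.*

(iii) *$\sigma$ commutes with the projections to $\operatorname{Gal}(k_\infty/k)$.*

*Proof.* (i) As $\sigma$ maps inertia into inertia, $H_C$ is a quotient of the fundamental group of a proper curve over $\mathbb F$. So it is finitely generated. It is normalized by a lift of a nonzero power of Frobenius.

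It suffices to find one $C$ with $\Pi_C$ non-abelian and $H_C\ne1$. Indeed, $H_{C'}$ is then nontrivial for every $C'$ dominating $C$, hence open by Proposition 1.1. The general case follows by taking images.

Choose $\Delta_C$ normal in $\Delta$, and so small that $\Pi_C$ is non-abelian and $H/(H\cap\Delta_C)$ surjects onto $(\mathbb Z/\ell^2)^2$. This finite group contains a subgroup $P\simeq(\mathbb Z/\ell)^2$. If $H_C=1$, the natural extension of $P$ by $\Pi_C$ splits. Then $H^i(P,\mathbb F_\ell)$, which has dimension $i+1$, injects into the equivariant cohomology $H^i_P(C,\mathbb F_\ell)$. But the latter has bounded dimension, because the point stabilizers are cyclic. This is a contradiction.

(ii) Suppose that $D(y)=\emptyset$ for infinitely many $y$. Since $\operatorname{Pic}(Y_{k_\infty})/\ell$ is finite, there are cyclic covers $C$ of degree $\ell$ branched at arbitrarily many of these points and nowhere else. The ranks of the groups $\Pi_C$, and hence of their open subgroups $H_C$, are unbounded. However, the corresponding covers of $\overline X$ are étale of degree $\le\ell$, so the ranks of the $H_C$ are bounded.

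(iii) The two maps $G_K\to\operatorname{Gal}(k_\infty/k)\simeq\mathbb Z_\ell$ kill $\overline G_K$. They agree on the decomposition group of an active place, since $\operatorname{Gal}(k_\infty/k)$ acts faithfully on $\mathbb Z_\ell(1)$. Hence they agree. ∎

A pro-$\ell$ sheaf $\mathcal F$ on an open subset of $Y$ gives a representation $\sigma^*\mathcal F$ of $G_K$. By (iii), its Frobenius eigenvalues at $x\in D(y)$ are those of $\mathcal F$ at $y$, over any finite field over which both points are rational. We extend constants freely when $\mathcal F$ is only defined over a larger subfield of $k_\infty$.

**Remark 2.3.** Let $f\in L^\ell$ be non-constant. Let $k'$ be the constant field of $L(f)$, and let $K'/K$ correspond to $L(f)$ under $\sigma$. The composite
$$\sigma_f:G_{K'}\to G^\ell_{L(f)}\to G^\ell_{k'(f)}$$
again has non-metacyclic image. Indeed, by Lemma 2.2(i), this image has a non-abelian surface group as a subquotient. The active places of $\sigma_f$ are those of $\sigma$, and its local correspondence is $\phi$ followed by restriction.

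**Proposition 2.4** (Finiteness of the Fibers). *Assume that $Y=\mathbb P^1$.*

(i) *$D(y)$ is finite for every $y\in\mathbb P^1(k_\infty)$.*

(ii) *For finite $S\subset\mathbb P^1(k_\infty)$ with $\sharp S\ge3$, the homomorphism*
$$\pi_1(\overline X\smallsetminus D(S))\to\Pi_S=\pi_1(\mathbb P^1_{k_\infty}\smallsetminus S)^\ell=\pi_1(\mathbb P^1_{\mathbb F}\smallsetminus S)^\ell$$
*induced by $\sigma$ is open.*

*Proof.* (i) Choose $\mu\in PGL_2(k_\infty)$ with $\mu(y)=y_0$, and set $W'=\sigma^*\mu^*V'$. The sheaf $\mu^*V'$ becomes everywhere unramified on some $\ell$-cover $C$. Hence $W'$ is ramified at only finitely many places, and it is irreducible by Lemma 2.2(i). So its Frobenius eigenvalues are algebraic.

By Lemma 2.2(ii), the gap of $W'$ equals the generic gap of $V'$ at infinitely many points. This is therefore the generic gap of $W'$. At the points of $D(y)$ the gap is different, so $D(y)$ is finite.

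(ii) By (i), the image has finite rank $r$. For $i\ge2$, let $\Pi_{S,i}$ be the quotient of $\Pi_S$ by the $\ell^i$-th powers of the inertia elements. It has an open subgroup of the form $\Pi_C$, and its Euler characteristic is $2-(1-\ell^{-i})\sharp S\le-1/4$.

The image in $\Pi_{S,i}$ is open by Lemma 2.2(i). Having rank $\le r$, it has Euler characteristic $\ge-r$, so its index is $\le4r$. Since $\Pi_S=\varprojlim\Pi_{S,i}$, the assertion follows. ∎

## §3. Abelian varieties and canonical differentials

In this section and the next, $L=k(u)$. We regard $D(y)$ as a reduced divisor on $\overline X$. Our aim here is to prove the following.

**Proposition 3.1** (Canonical Differentials). *Let $f\in k_\infty(u)$ be non-constant. Assume that $S=f^{-1}(S_0)$ and $Z=f^{-1}(Z_0)$ lie in $\mathbb P^1(k_\infty)$, and that $D(S)\ne\emptyset$. Then there is a nonzero rational section $\Omega_f$ of $(\Omega^1_{\overline X})^{\otimes(p-1)}$ such that*
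$$\operatorname{div}\Omega_f=\sum_y w(f(y))\,D(y)+R_f,\qquad R_f\ge0 .$$
*If $x\in D(S)$ is not in the support of $R_f$, and $t$ is a uniformizer at $x$, then $\Omega_f/(dt/t)^{p-1}$ takes the value $1$ at $x$.*

### 3.1. The abelian variety

We use the following theorem ([Drinfeld1], [Drinfeld2]; for this formulation cf. [KP], Theorem 1.3).

**Theorem (Drinfeld).** *Let $W$ be an irreducible sheaf of rank two with determinant $\overline{\mathbb Q}_\ell(-1)$ on a smooth affine curve over a finite field. Assume that $W$ has infinite monodromy at some boundary point. Let $E$ be the field generated by its Frobenius traces. Then there is an abelian scheme $A$ over the curve, with $\dim A=[E:\mathbb Q]$ and $\operatorname{End}(A)\otimes\mathbb Q=E$, such that $W$ is the summand of $H^1(A)$ belonging to $E\subset\overline{\mathbb Q}_\ell$.*

Work over a sufficiently large finite field $k_1$. Set $Y^\circ=\mathbb P^1\smallsetminus S$ and $X^\circ=X\smallsetminus D(S)$. The sheaf $W=\sigma^*f^*V$ on $X^\circ$ is irreducible by Proposition 2.4(ii). It has nontrivial unipotent monodromy at each point of $D(S)$. Let $A$ and $E$ be given by the theorem.

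The field $E$ is totally real, by purity and the shape of the determinant. After an isogeny, $\mathcal O_E$ acts on $A$. At a point of $D(S)$ the reduction is semistable, with a nonzero $E$-stable toric part. So it is totally toric. In particular, $A$ is generically ordinary.

Let $\mathfrak p$ be the prime of $E$ defined by $j$. Set $O=\mathcal O_{E,\mathfrak p}$, $n=[E_{\mathfrak p}:\mathbb Q_p]$ and $\mathcal G=A[\mathfrak p^\infty]$. Let $Z'\subset X^\circ$ be the finite set where $\mathcal G$ is not ordinary. At these points all slopes lie strictly between $0$ and $1$. They are exactly the points where the trace of $W$ is not a $j$-adic unit. Hence $D(Z)\subset Z'$.

Using a polarization, we see that the generic fiber of $\mathcal G$ is an extension of $(E_{\mathfrak p}/O)(\beta)$ by $\mu_{p^\infty}\otimes O(\beta^{-1})$. Here $\beta$ is an $O^\times$-valued character, unramified outside $Z'$. Its value at Frobenius is the unit root of $W$.

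For a field $F$, put $\mathcal K(F)=\varprojlim F^\times/(F^{\times})^{p^i}$. Over $K^{\rm sep}$ the above extension has a Kummer class
$$\xi\in\mathcal K(K^{\rm sep})\otimes_{\mathbb Z_p}O,$$
on which Galois acts by $\beta^{\pm2}$. At a point of $D(S)$ this class is the period of the rigid uniformization, so $\xi\ne0$.

We say that such a class *has rank one* if it equals $\xi_0\otimes c$. We then choose $\xi_0$ not divisible by $p$. The differential $(d\log\xi_0)^{p-1}$ is nonzero and independent of this choice. For elliptic curves this differential is classical (cf. [Ulmer]).

### 3.2. The non-ordinary points

**Lemma 3.2** (Local Structure). *Let $x\in Z'$, and assume that $\beta(I_x)$ has finite image in $O^\times/\mathbb Z_p^\times$. Then $\xi$ has rank one, and $(d\log\xi_0)^{p-1}$ vanishes at $x$ to order $\ge2$.*

*Proof.* Let $R=\mathbb F[[t]]$ be the completed local ring at $x$, and $F$ its fraction field. As $F/K$ is separable, $\mathcal K(K^{\rm sep})\to\mathcal K(F^{\rm sep})$ is injective, and remains so modulo $p$. So we may work over $R$.

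Let $\mathcal E^\dagger$ be the bounded Robba ring and $\mathcal E$ its $p$-adic completion. We use the following results of de Jong.

(a) The Dieudonné functor is an anti-equivalence over $R$ and over $F$, and restriction from $R$ to $F$ is fully faithful ([deJong1], [deJong2]).

(b) Let $M$ be a $\varphi$-module over $\mathcal E^\dagger$ with generic slopes $\le1$. If $M$ embeds $\mathcal E^\dagger$-linearly and $\varphi$-equivariantly in a $\varphi$-module $N$ over $\mathcal E$ of rank one and slope $1$, then the slope $1$ has multiplicity $\le1$ in $M$.

Statement (b) is the rank one case of the estimate used in [Tsuzuki]. It follows from [deJong2], §§5 and 8, in this way. Over the extended ring $\tilde{\mathcal E}^\dagger$, the slope $1$ part of $M$ is a submodule spanned by solutions of $\varphi m=pm$. Since $\tilde{\mathcal E}^\dagger\otimes_{\mathcal E^\dagger}\mathcal E\to\tilde{\mathcal E}$ is injective, these solutions inject into those in $N\otimes\tilde{\mathcal E}$, which form a $\mathbb Q_p$-line.

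Suppose first that $\beta(I_x)\subset\mathbb Z_p^\times$. Let $M$ be the $(\varphi,\nabla)$-module of $\mathcal G$ over $\mathcal E^\dagger$. By Dwork's trick, $M$ becomes constant over the Robba ring, with slopes in $(0,1)$. Hence every nonzero subquotient of $M$ has both $0$ and $1$ among its generic slopes.

The slope $1$ quotient of $M\otimes\mathcal E$ has the form $N\otimes_{\mathbb Q_p}E_{\mathfrak p}$, with $N$ of rank one. For a nonzero linear form $\lambda:E_{\mathfrak p}\to\mathbb Q_p$, let $M_\lambda$ be the resulting image of $M$ in $N$. The $M_\lambda$ are all isomorphic, as $E_{\mathfrak p}^\times$ permutes the forms transitively.

Let $\lambda_1,\dots,\lambda_n$ be a basis of the space of forms. By (b), the map $M\to\bigoplus M_{\lambda_i}$ is an isomorphism on slope $1$ quotients. Its kernel and cokernel do not have the slope $1$, so they vanish. By (a), $\mathcal G$ is isogenous to $\mathcal G_1^n$, with $\mathcal G_1$ of height $2$ over $R$.

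In general, this argument applies over a finite Galois extension $R'$ of $R$. The quasi-endomorphisms of $\mathcal G_{R'}$ are determined by the special fiber, so inertia acts trivially on them. They induce all of $\operatorname{End}_{\mathbb Q_p}(E_{\mathfrak p})$ on the étale quotient of the generic fiber. Thus $\beta(I_x)\subset\mathbb Z_p^\times$ after all.

Therefore $\xi$ has rank one, and $\xi_0$ spans the line of the Kummer class of $\mathcal G_1$. The group $\mathcal G_1$ is pulled back from the universal deformation of a supersingular elliptic curve. After removing Frobenius twists, which does not change the isogeny class, the classifying map is separable. So it suffices to show that the order is $2$ in the universal case.

Consider the differential of the universal elliptic curve on a modular curve of full level $\geq3$ prime to $p$, with genus $g$ and $c$ cusps. Its order is $0$ at ordinary points, by Serre–Tate theory, and $-(p-1)$ at the cusps. It has the same order at each of the $(p-1)(2g-2+c)/2$ supersingular points. Since its degree is $(p-1)(2g-2)$, that order is $2$. ∎

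The next lemma is the main point of this section. It uses the $p$-adic limits of symmetric power $L$-functions from the work of Dwork, Coleman and Wan (cf. [Wan], [Haessig]).

**Lemma 3.3.** *The hypothesis of Lemma 3.2 holds at some point of $Z'$.*

*Proof.* Suppose not. Then there is a character $\psi$ of $O^\times/\mathbb Z_p^\times$, of finite $p$-power order, such that $\psi\circ\beta$ is ramified at every point of $Z'$.

Choose a Kummer sheaf $\mathcal L$ on $Y^\circ$, of $\ell$-power order, which is so deeply ramified at each point of $S$ that $\sigma^*\mathcal L$ is ramified at each point of $D(S)$. For $s\geq0$, put $\mathcal F_s=\operatorname{Sym}^sf^*V\otimes\mathcal L$.

Neither $\mathcal F_s$ nor $\sigma^*\mathcal F_s$ has inertia invariants at any boundary point. So their $L$-functions are the reversed characteristic polynomials of Frobenius on $H^1$ of the geometric fundamental groups. By Proposition 2.4(ii), $\sigma^*$ is injective on $H^1$. Hence
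$$L(Y^\circ,\mathcal F_s,t)\quad\text{divides}\quad L(X^\circ,\sigma^*\mathcal F_s,t).\tag{3.1}$$

Let $O'\supset O$ be the ring of integers of a finite extension containing the values of $\mathcal L$ and $\psi$. For a closed point $y$ of $Y^\circ\smallsetminus Z$, let $\alpha_y\in\mathbb Z_p^\times$ be the unit root of $f^*V$, and $\alpha'_y$ the other root. Let $\mathcal L_y$ be the Frobenius value of $\mathcal L$. Define a power series over the group ring $O'[O^\times]$ by
$$\mathbf L_Y=\prod_{y}\prod_{i\ge0}\Big(1-[\alpha_y]\,(\alpha'_y/\alpha_y)^i\,\mathcal L_y\,t^{\deg y}\Big)^{-1}.$$
Define $\mathbf L_X$ in the same way from $W$ and $\sigma^*\mathcal L$ on $X^\circ\smallsetminus Z'$. Write $\mathbf L_X/\mathbf L_Y=\sum m_it^i$. We regard the $m_i$ as measures on $O^\times$ of norm $\le1$.

Let $\kappa_s(z)=z^s$. Comparing Euler factors, we see that $\kappa_s(\mathbf L_Y)$ and $\kappa_s(\mathbf L_X)$ are congruent to the two $L$-functions in (3.1), modulo a power of $p$ which tends to infinity with $s$. So $\sum\kappa_s(m_i)t^i$ is a polynomial modulo that power.

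As $N\to\infty$, the function $\kappa_{s+N!}$ tends uniformly to $\kappa_s$. It follows that $\kappa_s(m_i)\to0$ as $i\to\infty$, for each $s\ge0$. Polynomials are dense among continuous functions on $O^\times$ ([Kaplansky]), so also $\psi(m_i)\to0$. Thus $\psi(\mathbf L_X)/\psi(\mathbf L_Y)$ converges on the closed unit disc.

On this disc, the factors with $i\ge1$ multiply to a convergent unit. Also $\psi(\alpha_y)=1$. Hence every zero of
$$L(Y^\circ\smallsetminus Z,\mathcal L,t)=L(Y^\circ,\mathcal L,t)\prod_{y\in Z}(1-\mathcal L_y\,t^{\deg y})$$
in the disc is a zero of $L(X^\circ\smallsetminus Z',\psi(\beta)\,\sigma^*\mathcal L,t)$.

The first function vanishes at a root of unity, since $Z\ne\emptyset$. The second is the $L$-function of a character of finite order which is ramified at every boundary point. By Weil, its zeros have complex absolute value $(\sharp k_1)^{-1/2}$. This is a contradiction. ∎

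*Proof of Proposition 3.1.* By Lemmas 3.3 and 3.2, $\xi=\xi_0\otimes c$. Galois acts on $\xi$ by $\beta^{\pm2}$, so $\beta^2$ takes values in $\mathbb Z_p^\times$. This has two consequences. First, $\Omega_f=(d\log\xi_0)^{p-1}$ descends to $\overline X$. Second, Lemma 3.2 applies at *every* point of $Z'\supset D(Z)$, so $\Omega_f$ has order $\ge2$ there.

At a point of $X^\circ\smallsetminus Z'$, the class $\xi_0$ is a principal unit, so $\Omega_f$ is regular. At a point of $D(S)$, it lies in $\mathcal K(\mathbb F((t)))$. So $d\log\xi_0$ has at most a simple pole, with residue in $\mathbb F_p$. Both assertions follow. ∎

## §4. The fibers of the local correspondence

We keep the assumption $L=k(u)$. Our aim in this section is to prove the following.

**Proposition 4.1** (The Fibers Form a Pencil). *There is a separable morphism $U:\overline X\to\mathbb P^1$, of some degree $d$, such that $D(y)$ is a reduced fiber of $U$ for all $y\in\mathbb P^1(k_\infty)$ outside a finite set. The size of this set is bounded in terms of $p,\ell,g_X,d$.*

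Write $N(y)=\sharp D(y)$ and $n_Q=(Q-1)/\sharp k_0^\times$. The inverse image of $k_0^\times$ under $z\mapsto z^{n_Q}$ is $\mathbb F_Q^\times$. So, for large $Q$, Proposition 3.1 applies to $f=\mu^{n_Q}$ for every Möbius function $\mu\in PGL_2(\mathbb F_Q)$.

**Lemma 4.2** (Constancy of the Degree). *There are an integer $d\ge1$ and a finite set $T$ such that $N(y)=d$ for $y\in\mathbb P^1(k_\infty)\smallsetminus T$. Both $\sharp T$ and $\max N$ are bounded in terms of $p,\ell,g_X,d$.*

*Proof.* In this proof, implied constants depend only on $p,\ell,g_X$. Set
$$I(\mu)=\sum_y w(\mu(y)^{n_Q})N(y).$$
Proposition 3.1 gives $I(\mu)\le(p-1)(2g_X-2)$.

Let $a,a'$ be the zero and the pole of $\mu$. Sum $I(c\mu)$ over a set of $c\in\mathbb F_Q^\times$ whose $n_Q$-th powers run once through $k_0^\times$. By (1.1), the sum is $-(p-1)\,\sharp k_0^\times\,(N(a)+N(a'))$. Together with the upper bound, this gives
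$$|I(\mu)|\ll1+N(a)+N(a').$$

Let $\overline N$ be the mean of $N$ on $\mathbb P^1(\mathbb F_Q)$, and put $\Theta=\sum_{y\in\mathbb P^1(\mathbb F_Q)}(N(y)-\overline N)^2$. As $PGL_2(\mathbb F_Q)$ is doubly transitive, the variance of $I(\mu)$ equals
$$\frac{\Theta}{Q}\sum_{z\in\mathbb P^1(\mathbb F_Q)}\big(w(z^{n_Q})-\overline w\big)^2\gg\Theta ,$$
where $\overline w$ is the mean of $w(z^{n_Q})$. Hence $\Theta\ll1+\overline N^2+\Theta/Q$. For large $Q$ we obtain $\Theta\le C(1+\overline N^2)$, with $C$ depending only on $p,\ell,g_X$.

Restricting the sum $\Theta$ to a fixed set of more than $2C$ points shows that $\overline N$ is bounded as $Q\to\infty$. So $\Theta$ is bounded. Thus $N$ equals the integer nearest to $\overline N$ at all but boundedly many points of $\mathbb P^1(\mathbb F_Q)$. This integer $d$ is therefore independent of $Q$ for large $Q$, and it is positive by Lemma 2.2(ii). The last assertion follows from $\Theta\le C(1+(d+1)^2)$. ∎

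From now on, constants may also depend on $d$. We next eliminate the error terms $R_f$.

**Lemma 4.3** (Functions with Prescribed Divisor and Values). *There are a finite field $\mathbb F_q$ between $k$ and $k_\infty$, a constant $C_1$, and a finite set $\mathcal R$ of nonzero functions $r:\mathbb F_q\smallsetminus\{0,1\}\to\mathbb Z$ (extended by zero), with the following property.*

*Let $m$ be a sufficiently large power of $\ell$. Let $v=\mu^m$, with $\mu\in PGL_2(k_\infty)$, and assume that $v^{-1}(\mathbb P^1(\mathbb F_q))$ avoids $T$. Then there are $r\in\mathcal R$ and $h\in K\mathbb F$ such that*
$$\operatorname{div}h=\sum_y r(v(y))\,D(y),$$
*and $h=1$ at all but at most $C_1$ points of $D(v^{-1}(1))$.*

*Proof.* Let $q$ be large, to be fixed below. Consider the functions
$$b(z)=\Big(\frac{z-a}{z-a'}\Big)^{n_q},\qquad a\ne a'\in\mathbb F_q\smallsetminus\{0,1\},$$
which satisfy $b(0)=b(1)=1$. Note that $b(\infty)=1$ as well. Let $\mathcal B$ contain one such function for each admissible unordered pair $\{a,a'\}$. By the pigeonhole principle, $\sharp\mathcal B\gg q^2$.

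Put $w_b=w\circ b$. It is supported on $\mathbb P^1(\mathbb F_q)$ and equals $-(p-1)$ at $0,1,\infty$. By (1.1), its sum over $\mathbb F_q^\times$ is zero.

By (1.1) again, $w|_{k_0^\times}$ is a combination of nontrivial characters. So Weil's bound gives $|\langle w_b,w_{b'}\rangle|\ll\sqrt q$ for $b\ne b'$, while $\langle w_b,w_b\rangle\asymp q$. A Gram matrix $G$ has rank at least $(\operatorname{tr}G)^2/\operatorname{tr}(G^2)$. Hence, for some $c_1>0$ independent of $q$,
$$\text{any }q\text{ of the }w_b\text{ span a space of dimension}\ \ge c_1q.\tag{4.1}$$

Apply Proposition 3.1 to $b\circ v$, and write $\Omega_b$ and $R_b$ for the result. We have $\sum_yw_b(v(y))=-2(p-1)$, and $N(y)=d$ at each point occurring in this sum. So
$$\deg R_b=(p-1)(2g_X-2+2d),$$
independently of $b$, $q$ and $m$. Let $\Xi$ be the union of the supports of the $R_b$. Its size is at most a constant $C_1$, which depends on $q$ but not on $m$ or $\mu$.

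For integers $e_b$ with $\sum e_b=0$, the product $h_e=\prod\Omega_b^{e_b}$ is a rational function. It satisfies
$$\operatorname{div}h_e=\sum_y\Big(\sum_be_bw_b\Big)(v(y))\,D(y)+\sum_be_bR_b,\qquad h_e=1\ \text{on }D(v^{-1}(1))\smallsetminus\Xi .$$

Let $e$ run through a fixed basis of the linear relations among the $w_b$. These satisfy $\sum e_b=0$. The degree of $h_e$ is then bounded independently of $m$, but $h_e=1$ at $md-C_1$ points or more. So, for large $m$, we have $h_e=1$ and $\sum e_bR_b=0$. Thus the $R_b$ span a space of dimension $\le q+1$, and consequently $\sharp\Xi\ll q$.

Divide $\Xi$ into a large but bounded number of nearly equal parts. Each $R_b$ meets at most $\deg R_b$ of them. By the pigeonhole principle, some set of at most $c_1q/2$ points contains the supports of $\gg q^2$ of the $R_b$. We fix $q$ so large that this number is at least $q$ and $c_1q>2$.

By (4.1), there is now an integer vector $e$ with
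$$\sum e_b=0,\qquad\sum e_bR_b=0,\qquad r=\sum e_bw_b\ne0 .$$
Only finitely many matrices of multiplicities of the $R_b$ can occur. So $e$ can be taken from a finite set independent of $m$ and $\mu$. Take $h=h_e$. ∎

The following lemma uses the Cauchy–Schwarz method of [Gowers].

**Lemma 4.4.** *Given $\delta>0$ and integers $s,e\ge1$ and $r_0\ne0$, there is $\eta>0$ with the following property. Let $J$ be an abelian group with $\sharp J[i]\le i^e$ for all $i\geq1$. Let $B\subset\mathbb F_Q$, let $t_0,\dots,t_s\in\mathbb F_Q$ be distinct, and let $a_0,\dots,a_s:\mathbb F_Q\to J$ be maps. Assume that*
$$\lambda t_0+\nu\in B,\qquad r_0\,a_0(\lambda t_0+\nu)+\sum_{i=1}^sa_i(\lambda t_i+\nu)=0$$
*for at least $\delta Q^2$ pairs $(\lambda,\nu)\in\mathbb F_Q^2$. Then $a_0$ is constant on some set of at least $\eta Q$ points of $B$.*

*Proof.* Put $a=r_0a_0|_B$ and $\partial_ha(z)=a(z+h)-a(z)$. Let $(P_i)$ be the statement that $\partial_{h_1}\cdots\partial_{h_i}a(z)$ is defined and zero for $\gg Q^{i+1}$ tuples $(z,h_1,\dots,h_i)$.

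By $s$ applications of the Cauchy–Schwarz inequality, the given set of pairs contains a proportion $\geq\delta^{2^s}$ of all parallelepipeds with edge directions $(1,-t_1),\dots,(1,-t_s)$. The alternating sum over such a parallelepiped kills $a_1,\dots,a_s$. This proves $(P_s)$.

Assume $(P_i)$ with $i\ge2$. For $\gg Q^{i-2}$ tuples $(h_1,\dots,h_{i-2})$, the graph of $a'=\partial_{h_1}\cdots\partial_{h_{i-2}}a$ has $\gg Q^3$ additive quadruples in $\mathbb F_Q\times J$. By the Balog–Szemerédi–Gowers theorem, this graph has a subset $\Gamma$ with $\sharp\Gamma\gg Q$ and $\sharp(\Gamma+\Gamma)\ll Q$. By Plünnecke's inequality, the $(p+1)$-fold sumset of $\Gamma$ has $\ll Q$ elements. (For both results, see [TV].)

This sumset contains the translates $\Gamma+(0,pa'(z))$ for $(z,a'(z))\in\Gamma$. Distinct translates are disjoint, as $\Gamma$ is a graph. So $pa'$, and hence $a'$, takes boundedly many values on $\Gamma$. This gives $(P_{i-1})$.

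By descending induction we obtain $(P_1)$. Since $J[r_0]$ is bounded, the lemma follows. ∎

*Proof of Proposition 4.1.* We proceed in three steps.

*Step 1. For each $\epsilon>0$ there is $\eta>0$ such that the following holds for large $Q$. Let $B\subset\mathbb P^1(\mathbb F_Q)\smallsetminus T$ have at least $\epsilon Q$ elements. Then, for all but $\epsilon Q$ points $y\in\mathbb P^1(\mathbb F_Q)$, some pencil contains $D(y)$ together with $D(z)$ for at least $\eta Q$ points $z\in B$.*

Choose $\mu\in PGL_2(\mathbb F_Q)$ uniformly at random, and put $v=\mu^m$ and $y=\mu^{-1}(1)$. We take $Q$ so large that $\mathbb F_Q$ contains all $m$-th roots of elements of $\mathbb F_q$. For each $v$ to which Lemma 4.3 applies, fix $r$ and $h$. Call $\mu$ *good* if:

1. Lemma 4.3 applies to $v$;
2. $h=1$ on $D(y)$;
3. $v^{-1}(c)$ meets $B$ for every $c\in\mathbb F_q^\times$.

Condition 1 fails with probability $O(m/Q)$. Given $v$, the point $y$ is uniformly distributed on $v^{-1}(1)$, so condition 2 fails with probability $\le C_1/m$. Condition 3 fails with probability $O(1/\epsilon m)$, by double transitivity and Chebyshev's inequality.

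Choose $m$, and then $Q$, so that the total is $\le\epsilon/3$. Then, for all but $\epsilon Q$ points $y$, at least half of the $\mu$ with $\mu(y)=1$ are good.

Fix such a point $y$, and choose a coordinate in which $y=\infty$. The maps $\mu$ in question are given by
$$\mu^{-1}(t)=\frac{\lambda}{t-1}+\nu,\qquad(\lambda,\nu)\in\mathbb F_Q^\times\times\mathbb F_Q .$$
Let $J$ be the group of divisors on $\overline X$ prime to $D(y)$, modulo divisors of functions equal to $1$ on $D(y)$. Then $\sharp J[i]\le i^{2g_X+d}$. For good $\mu$ we have
$$\sum_t r(t^m)\,\big[D(\mu^{-1}(t))\big]=0\quad\text{in }J,$$
and some $t$ with $r(t^m)\ne0$ satisfies $\mu^{-1}(t)\in B$.

By the pigeonhole principle, the same $r$ and the same $t$ occur for $\gg Q^2$ pairs $(\lambda,\nu)$. By Lemma 4.4, the class $[D(z)]\in J$ is the same for at least $\eta Q$ points $z\in B$.

For two such points, $D(z)-D(z')$ is the divisor of a function of degree $d$ which equals $1$ at the $d$ points of $D(y)$. So $D(z')$ lies in the pencil spanned by $D(y)$ and $D(z)$. This completes Step 1.

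*Step 2. Some pencil $\mathcal P_Q$ contains $D(y)$ for all but $o(Q)$ points $y\in\mathbb P^1(\mathbb F_Q)$.*

Step 1 with $\epsilon=1/2$ gives a pencil $\mathcal P_Q$ containing $D(z)$ for all $z$ in a set $B$ of at least $\eta_0Q$ points. Apply Step 1 to this $B$, with any $\epsilon\le\eta_0$. The pencils obtained share two members with $\mathcal P_Q$, so they equal $\mathcal P_Q$.

*Step 3. The number of exceptions is bounded in terms of $p,\ell,g_X,d$.*

The pencil $\mathcal P_Q$ has disjoint reduced members, so it defines a separable morphism $U$ of degree $d$. Let $B'$ be the set of $y\in\mathbb P^1(\mathbb F_Q)\smallsetminus T$ for which $D(y)$ is not a fiber of $U$.

Let $f=\mu^{n_Q}$ with $\mu\in PGL_2(\mathbb F_Q)$. By Lemma 4.2, $\deg R_f$ is bounded. Choose a rational $(p-1)$-differential $\Omega'$ on $\mathbb P^1$ which has order $w(f(y))$ at $U(D(y))$ for each $y\in\mathbb P^1(\mathbb F_Q)\smallsetminus(B'\cup T)$, and which has at most one further zero or pole. That zero or pole has order $o(Q)$. So the function $h=\Omega_f/U^*\Omega'$ has degree $o(Q)$.

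By the last assertion of Proposition 3.1, $h$ is constant on $\gg Q$ fibers of $U$. On each component of $\overline X\times_{\mathbb P^1}\overline X$, the function $h(x)-h(x')$ therefore has degree $o(Q)$ and $\gg Q$ zeros. So it vanishes for large $Q$, and $h\in\mathbb F(U)$. Hence the order of $\Omega_f$ is constant along each unramified fiber of $U$.

Discard the boundedly many $y\in B'$ for which $D(y)$ meets a ramified fiber. For each remaining $y$, choose $x\in D(y)$ and $x'\notin D(y)$ in the same fiber. By double transitivity, the coefficients of $x$ and $x'$ in $\sum_zw(f(z))D(z)$ differ for a proportion $\gg1$ of the $\mu$. When they differ, $x$ or $x'$ lies in the support of $R_f$. For each $\mu$, this can happen for only boundedly many $y$. Averaging over $\mu$ bounds $\sharp B'$.

It follows that $\mathcal P_Q$ is independent of $Q$ for large $Q$, and the proposition is proved. ∎

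## §5. Recovering the field structure

**Lemma 5.1.** *Let $L=k(u)$. There are a non-constant $U\in K\mathbb F$ and $\tau\in\operatorname{Aut}(k_\infty)$ such that $D(y)=U^{-1}(\tau y)$ for all but finitely many $y\in k_\infty$.*

*Proof.* Take $U$ as in Proposition 4.1. Write $D(y)=U^{-1}(\theta(y))$, where $\theta$ is injective and is defined outside a finite set.

Let $\gamma\in PGL_2(k_\infty)$ be an involution, and let $u'$ generate the fixed field of $\gamma$ in $k_\infty(u)$. Apply Proposition 4.1 to $\sigma_{u'}$ (cf. Remark 2.3). The curve $\overline X$ is unchanged, and the fiber over $u'(y)$ is $D(y)\cup D(\gamma y)$. We obtain a separable function $U'$ of degree $2d$.

As $U'$ is constant on infinitely many fibers of $U$, it is a separable quadratic function of $U$. Let $\rho(\gamma)\in PGL_2(\mathbb F)$ be the associated involution. Then
$$\theta(\gamma y)=\rho(\gamma)\,\theta(y)\tag{5.1}$$
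outside a set whose size is bounded independently of $\gamma$.

Translations and dilations are products of at most two involutions. So $\rho$ extends to an injective homomorphism on the affine group of $k_\infty$, and (5.1) still holds with boundedly many exceptions.

The translations map to an infinite abelian group of exponent $p$. After a Möbius change of $U$, the translation by $c$ therefore maps to the translation by $\tau(c)$, where $\tau$ is additive and $\tau(1)=1$. The images of the dilations normalize this group, which shows that $\tau$ is multiplicative. Thus $\tau\in\operatorname{Aut}(k_\infty)$.

By (5.1), the function $\theta-\tau$ takes equal values at all but $O(Q)$ pairs of points of $\mathbb F_Q$. So it is constant outside a finite set. Subtract this constant from $U$. ∎

**Lemma 5.2.** *Let $\tau\in\operatorname{Aut}(k_\infty)$ and $0\ne P\in\mathbb F[s,t]$. Assume that, for all large $Q$, we have $P(z,\tau z)=0$ for $\gg Q$ elements $z\in\mathbb F_Q$. Then $\tau$ is an integral power of the $p$-th power map $\operatorname{Frob}$.*

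*Proof.* Write $\tau|_{\mathbb F_Q}=\operatorname{Frob}^i$ with $p^{|i|}\le\sqrt Q$. If $i\ge0$, the polynomial $P(s,s^{p^i})$ has degree $O(\sqrt Q)$ and $\gg Q$ roots. So $t-s^{p^i}$ divides $P$ for large $Q$. The case $i<0$ is symmetric. Hence $i$ is bounded, and one value occurs for infinitely many $Q$. ∎

We now return to an arbitrary $L$, as in §2. Call an embedding $\iota:L^\ell\to\overline K$ *virtually equivariant* if $\iota\circ\sigma(g)=g\circ\iota$ for all $g$ in some open subgroup of $G_K$.

**Proposition 5.3.** *A virtually equivariant embedding exists, and it is unique up to integral powers of $\operatorname{Frob}$.*

*Proof.* Let $\mathcal X$ be the set of active places $\tilde x$ such that $\phi(\tilde x)$ lies above a point of $Y(k_\infty)$. The residue field of $\phi(\tilde x)$ is then $k_\infty$. We say *almost all* $\tilde x\in\mathcal X$ to mean all except those above finitely many points of $\overline X$. By Lemma 2.2(ii), an element of $\overline K$ is determined by its values at almost all $\tilde x\in\mathcal X$.

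Let $f\in L^\ell$ be non-constant. Apply Lemma 5.1 and Proposition 2.4(i) to $\sigma_f$. We obtain a non-constant $\iota(f)\in\overline K$ and $\tau_f\in\operatorname{Aut}(k_\infty)$ with
$$\iota(f)(\tilde x)=\tau_f\big(f(\phi\tilde x)\big)\qquad\text{for almost all }\tilde x\in\mathcal X.\tag{5.2}$$

Fix a non-constant $f_0\in L$, and put $\tau=\tau_{f_0}$. The functions $f,f_0$ are algebraically dependent, and so are $\iota(f),\iota(f_0)$. By (5.2) and elimination, the points $(\tau z,\tau_fz)$, with $z=f_0(\phi\tilde x)$, lie on a fixed plane curve. By Lemma 2.2(ii), these $z$ include $\gg Q$ elements of $\mathbb F_Q$.

Lemma 5.2 shows that $\tau_f\tau^{-1}$ is a power of $\operatorname{Frob}$. After replacing $\iota(f)$ by a Frobenius twist, we may assume that $\tau_f=\tau$ for all $f$. Put $\iota=\tau$ on the constants. Since (5.2) characterizes $\iota(f)$, the map $\iota$ is additive and multiplicative.

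The map $\phi$ is equivariant. By Lemma 2.2(iii), we have $g\tau=\tau\sigma(g)$ on $k_\infty$. So (5.2) also gives $\iota(\sigma(g)f)=g\,\iota(f)$.

For uniqueness, let $\iota'$ be virtually equivariant, and let $\tilde x\in\mathcal X$. The place of $L^\ell$ induced by $\tilde x$ through $\iota'$ is fixed by an open subgroup of $\sigma(D_{\tilde x})$. So it equals $\phi(\tilde x)$. Hence $\iota'$ satisfies (5.2) with the automorphism $\tau'=\iota'|_{k_\infty}$. As before, $\tau'=\operatorname{Frob}^i\tau$ for some $i$, and then $\iota'=\operatorname{Frob}^i\iota$. ∎

Call an embedding $\iota$ *normalized* if it sends a separating element of $L$ into $K^{\rm sep}\smallsetminus(K^{\rm sep})^p$. This condition is independent of the separating element, and exactly one Frobenius twist of a given embedding satisfies it. A normalized embedding maps separable extensions of $L$ into $K^{\rm sep}$.

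*Proof of Theorem B.* Assume that the image of $\sigma$ is not metacyclic. Proposition 5.3, applied over $Kk$, gives a unique normalized, virtually equivariant embedding $\iota$. For any $g\in G_K$, the embedding $g\circ\iota\circ\sigma(g)^{-1}$ has the same two properties, so it equals $\iota$. Thus $\iota$ is equivariant, and $\iota(L)\subset K$. Normalization means exactly that $K/\iota(L)$ is separable. ∎

*Proof of Theorem A.* Regard $\sigma$ as a homomorphism on $G_K$. Let $L'\subset\tilde L$ be a finite Galois extension of $L$ containing $k_0$, and let $K'$ be the corresponding extension of $K$. By assumption $L'^{\,\ell}\subset\tilde L$. The induced map $G_{K'}\to G^\ell_{L'}$ is open, so its image is not metacyclic.

By Proposition 5.3, there is a unique normalized, virtually equivariant embedding $L'^{\,\ell}\to K^{\rm sep}$. By uniqueness, these embeddings are compatible as $L'$ varies. They are $G_K$-equivariant, as in the preceding proof. So they define an equivariant embedding $\iota:\tilde L\to K^{\rm sep}$.

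Equivariance implies that $\iota(\tilde L)\subset\tilde K$ and $\iota(L)\subset K$. The extension $K/\iota(L)$ is separable by normalization. Uniqueness of $\iota$ follows from uniqueness on each $L'^{\,\ell}$.

Finally, suppose that $\ell\in\Sigma$. The extension of $L$ with group $G_L^{(\Sigma)}$ contains $\mathbb F$ and has no cyclic extension of degree $\ell$. So the existence and uniqueness of $\iota$ give the surjectivity and injectivity in the Hom-form. ∎
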